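# Morley's conjecture may fail for uncountable theories

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $I(\lambda,T)$ be the number of models of $T$ of cardinality $\lambda$, up to isomorphism. We consider

**0.1 Conjecture.** If $T$ is a complete first order theory and $|T|+\aleph_0<\lambda<\mu$, then $I(\lambda,T)\le I(\mu,T)$.

For countable $T$ this is Morley's conjecture. It was proved by Shelah [Sh:c] and again by Hart [Ha89], and the possible spectra are listed in [HHL00]. For arbitrary $T$ it is known if $T$ is unsuperstable [Sh:c, VIII] or categorical in some $\lambda>|T|$ [Sh 31]. Extending the rest of the classification to uncountable $T$ is among the problems of [Sh 702, §4]. The closest negative result we know is due to Chowdhury and Hart [ChHa97]: an uncountable unidimensional theory without OTOP need not have prime models over pairs. As far as we know, neither a proof of 0.1 nor a consistent counterexample was available.

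Our main result is 6.1. Suppose $\kappa$ is a singular strong limit of uncountable cofinality, $\square_\kappa$ holds and $2^\kappa<2^{\kappa^+}$. Then some complete $T$ of cardinality $\kappa$ satisfies
$$I(\kappa^+,T)>2^\kappa\ge I(\kappa^{++},T).$$
So 0.1 is false in $L$, and indeed whenever $0^\sharp$ does not exist. We do not decide whether ZFC alone refutes it.

The plan is as follows. Each point of a model carries $\kappa$ bits, which are decoded in fewer than $\kappa^+$ rounds (§1, §2). The bits are stored in affine spaces, so a suitable translation erases them (§3). Two points which misbehave before round $\beta$ supply translations erasing all later rounds of all points. Among $\kappa^{++}$ points some pair misbehaves, and little survives (§4). Every other way of enlarging a model erases the bits too. But $\square_\kappa$ provides $\kappa^+$ well behaved points, and then nothing is erased (§5).

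Some ingredients have precedents. Coding by torsors over $\mathbb F_2$ appears in [HaSh 323]. Storing information in a coset of a dense subgroup of a compact group is the familiar way to get a unidimensional theory with OTOP, which we believe is due to Hrushovski. Newelski [Ne89] showed that Lachlan's two-cardinal theorem can fail for uncountable superstable theories, so that enlarging a model forces a given part of it to grow. Claim 1.3 is a variant of Todorčević's walks along a square sequence [To07].

**0.2 Hypothesis.** $\kappa$ is a strong limit cardinal with $\aleph_0<\operatorname{cf}\kappa<\kappa$, so $\kappa^{\aleph_0}=\kappa$. The infinite cardinals $\kappa_i$ $(i<\operatorname{cf}\kappa)$ increase to $\kappa$.

**0.3 Notation.** 1) Truth values are elements of $\mathbb F_2$, and all vector spaces are over $\mathbb F_2$.

2) Trees have a least node and height $\le\omega$. A node $\nu$ has depth $|\nu|$, predecessor $\nu^-$, and set of immediate successors $\operatorname{suc}(\nu)$.

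3) An *ultrafilter tree* is a tree without infinite branches, with an ultrafilter $U_\nu$ on $\operatorname{suc}(\nu)$ for each non-leaf $\nu$. For $R$ mapping the leaves to $\mathbb F_2$, let $\operatorname{val}_\nu(R)=R(\nu)$ at leaves, and $\operatorname{val}_\nu(R)=\lim_{U_\nu}\operatorname{val}_{\nu'}(R)$ otherwise. Each $\operatorname{val}_\nu$ commutes with finitary Boolean operations.

4) $D$ is the following ultrafilter tree. Its root $*$ has successors $i<\operatorname{cf}\kappa$, with an ultrafilter containing the final segments. The node $i$ has successors $(i,u)$ for finite $u\subseteq\kappa_i$, with an ultrafilter containing $\{(i,u):j\in u\}$ for each $j<\kappa_i$. Thus
$$\bigwedge_{j<\kappa}\varepsilon_j=\lim_i\lim_u\bigwedge_{j\in u}\varepsilon_j,\tag{$\odot$}$$
and similarly for disjunctions.

**0.4 Definition.** A *tower* on a tree consists of vector spaces $V_\nu$ and linear surjections $p:V_\nu\to V_{\nu^-}$. A *thread* is a $v\in\prod_\nu V_\nu$ with $p(v_\nu)=v_{\nu^-}$. It lies *over* its entry at the least node. It *starts at* $\sigma$ if $v_\nu=0$ whenever $\nu\not\ge\sigma$.

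**0.5 Observation.** 1) Let $F_\nu\subseteq V_\nu$ be subspaces with $p(F_\nu)=F_{\nu^-}$. Let $G_\sigma$ be the kernel of $p$ on $V_\sigma$ (all of $V_\sigma$ at the least node). Any basis of $G_\sigma$ modulo $G_\sigma\cap F_\sigma$ extends to a family $J_\sigma$ of threads starting at $\sigma$. For any such families, $\{j_\nu:j\in J_\sigma,\ \sigma\le\nu\}$ is a basis of $V_\nu$ modulo $F_\nu$.

2) Suppose the $V_\nu$ have bases $E_\nu$ with $p(E_\nu\cup\{0\})=E_{\nu^-}\cup\{0\}$. Let $f_\nu$ be a linear functional on $V_\nu$ such that, for $e\in E_\nu\cup\{0\}$, $f_\nu(e)$ depends only on $p(e)$. Then $f_\nu$ factors through $p$.

3) Suppose the tree is an ultrafilter tree, a functional $f_\nu$ is given at every node, and (2) applies at all nodes but the least. Suppose that for $\nu$ not a leaf, each $e\in E_\nu$ has preimages $e_{\nu'}$ $(\nu'\in\operatorname{suc}(\nu))$ with $f_\nu(e)=\lim_{U_\nu}f_{\nu'}(e_{\nu'})$. Then every thread satisfies $f_\nu(v_\nu)=\operatorname{val}_\nu\langle f_\pi(v_\pi):\pi\text{ a leaf}\rangle$.

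*Proof.* 1) Use induction on $|\nu|$ and the exact sequence
$$0\to G_\nu/(G_\nu\cap F_\nu)\to V_\nu/F_\nu\to V_{\nu^-}/F_{\nu^-}\to0.$$
2) Define $g_\nu$ on $E_{\nu^-}$ by $g_\nu(p(e))=f_\nu(e)$, and extend linearly.

3) The linear functionals $f_\nu$ and $\lim_{U_\nu}g_{\nu'}$ agree on $E_\nu$, hence everywhere. Now use well-founded induction. $\square_{0.5}$

## §1 Runs

We describe a machine with $\kappa$ states which reads one letter in each round and never repeats a state.

**1.1 Definition.** 1) A *state* is a sequence of length $\le\omega$ of ordinals from $[1,\kappa]$. The $\kappa$ states are ordered lexicographically, proper initial segments coming first. A *successor state* is a finite one whose last entry is a successor ordinal. The other nonempty states are *limit states*.

2) Let $s$ be a finite state. *Move* $0$ leads to $s^\frown\langle1\rangle$. If $s=t^\frown\langle i\rangle^\frown t'$, where $i<\kappa$ and $t'$ has length $k-1$, then *move* $k$ leads to $t^\frown\langle i+1\rangle$. There are no other moves.

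3) A *letter* is a $z\in{}^\omega2$. Let $\operatorname{nxt}(s,z)$ be the result of move $k$ at $s$, where $k$ is least with $z(k)=1$. If there is no such $k$ or no such move, $\operatorname{nxt}(s,z)$ is undefined.

4) Each limit state $s$ has a set $L_s$ of *rungs*. For infinite $s$ they are its finite initial segments. For $s=t^\frown\langle\ell\rangle$ they are the $t^\frown\langle i\rangle$, with $i$ in a fixed cofinal subset of $\ell\setminus\{0\}$ of size $<\kappa$. So $s=\sup L_s$. Fix an ultrafilter $U_s$ on $L_s$ containing the final segments.

5) A *run* is a sequence $h=\langle(s_\beta,z_\beta):\beta\le\delta\rangle$ such that:

- $s_0=\langle\rangle$, and $s_{\beta+1}=\operatorname{nxt}(s_\beta,z_\beta)$ for $\beta<\delta$;
- $s_\beta=\sup_{\gamma<\beta}s_\gamma$ for limit $\beta$;
- $\operatorname{nxt}(s_\delta,z_\delta)$ is undefined.

We say that $h$ *visits* $s_\beta$ in *round* $\beta$. The states increase, so the last round $\delta$ is $<\kappa^+$.

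**1.2 Observation.** 1) Suppose $\beta$ is a limit and $\langle(s_\gamma,z_\gamma):\gamma<\beta\rangle$ obeys the first two rules of 1.1(5). Then $\sup s_\gamma$ exists and is a limit state. All its rungs were visited, in rounds cofinal in $\beta$. Hence any recursive choice of letters produces a run.

2) A run which visits $U_s$-many rungs of $s$ visits $s$.

*Proof.* 1) Inductively, the set of visited states is closed under initial segments and under lowering the last entry. Let $t$ be the union of the finite sequences which are initial segments of $s_\gamma$ for all large $\gamma<\beta$.

If $t$ is infinite, its finite initial segments were visited, and they are cofinal among the visited states. If $t$ is finite, the entry of $s_\gamma$ following $t$ is eventually nondecreasing but not eventually constant. It therefore tends to a limit ordinal $\ell\le\kappa$. The states $t^\frown\langle i\rangle$ with $0<i<\ell$ were visited, and they are cofinal.

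2) Apply (1) at the supremum of the rounds of these rungs. $\square_{1.2}$

Recall that $\square_\kappa$ gives clubs $C_\alpha\subseteq\alpha$, for limit $\alpha<\kappa^+$, of order type $\le\kappa$, such that $C_\delta=C_\alpha\cap\delta$ whenever $\delta<\alpha$ is a limit point of $C_\alpha$.

**1.3 Claim.** Assume $\square_\kappa$. There are runs $h_\alpha$ $(\alpha<\kappa^+)$ such that $h_\alpha$ has last round $\alpha$, and any two have different letters in only finitely many of their common rounds.

*Proof.* Put $C_{\alpha+1}=\{\alpha\}$. For $\xi\le\alpha$ we define a map $A_{\xi,\alpha}$ from $[\xi,\alpha]$ to the finite states, by induction on $\alpha$. Let $A_{\xi,\alpha}(\xi)=\langle\rangle$. If $\xi<\alpha$, list $\{\xi\}\cup(C_\alpha\setminus\xi)\cup\{\alpha\}$ increasingly as $\langle\gamma_i:i\le\ell\rangle$, so $\ell\le\kappa$. Put
$$A_{\xi,\alpha}(\gamma_i)=\langle i\rangle\quad(i\text{ limit}),$$
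$$A_{\xi,\alpha}(\beta)=\langle i+1\rangle^\frown A_{\gamma_i+1,\gamma_{i+1}}(\beta)\quad(\gamma_i<\beta\le\gamma_{i+1}).$$
This is legitimate, since either $\gamma_{i+1}<\alpha$ or $\gamma_{i+1}=\gamma_i+1$.

By induction, $A_{\xi,\alpha}$ takes suprema at limits, and passes from $\beta$ to $\beta+1$ by a move, which we call $m_{\xi,\alpha}(\beta)$. For $i<\ell$, the number $m_{\xi,\alpha}(\gamma_i)$ is the length of $A_{\xi,\alpha}(\gamma_i)$.

$(*)$ If $\delta\in(\xi,\alpha]$ is a limit, then $m_{\xi,\alpha}$ and $m_{0,\delta}$ agree on a final segment of $\delta$.

[Why? Use induction on $\alpha$. If $\delta\in(\gamma_i+1,\gamma_{i+1}]$, apply the induction hypothesis. Otherwise $\delta=\gamma_i$ with $i$ limit, so $C_\alpha\cap\delta=C_\delta$. Let $\gamma<\gamma'$ be consecutive members of $C_\delta$ above $\xi$. Both functions agree with $m_{\gamma+1,\gamma'}$ on $[\gamma+1,\gamma')$. At $\gamma'$, both equal one plus the length of $A_{\gamma+1,\gamma'}(\gamma')$. At limit points of $C_\delta$ above $\xi$, both equal $1$.]

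Let $h_\alpha$ have the states $A_{0,\alpha}(\beta)$. For $\beta<\alpha$ its letter is the characteristic function of $\{m_{0,\alpha}(\beta)\}$, and its last letter is constantly $0$. By $(*)$, the set of common rounds where two of these runs differ has no limit point, so it is finite. $\square_{1.3}$

## §2 Reading a run from bits

We define a tree which decodes a run from $\kappa$ bits. The same tree will simulate the decoding of any other two runs.

**2.1 Definition.** The tree $N$ has least node $o$. The successors of $o$ are the *inputs* $\langle s,m\rangle$, where $s$ is a state and $m<\omega$. The input $\langle s,m\rangle$ is labelled $(s,0)$. The successors of every node other than $o$ are determined by its label, as follows.

(a) A node labelled $(\langle\rangle,0)$ is a leaf.

(b) For $s$ a limit state, $(s,0)$ has successors labelled $(r,0)$ for $r\in L_s$, with the ultrafilter $U_s$.

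(c) For $s$ a successor state, $(s,0)$ is a *selector*. It has a successor labelled $(r\to s)$ for each state $r$.

(d) $(r\to s)$ is a *guard*. It has one successor, labelled $(r,\omega)$.

(e) $(s,\omega)$ has successors labelled $(s,n)$ for $n<\omega$, with a nonprincipal ultrafilter.

(f) $(s,n+1)$ is the root of a copy of $D$, with its ultrafilters. The *middle* nodes of this copy are labelled $(s,n,i)$, and its top nodes are all labelled $(s,n)$.

Nodes which have been given an ultrafilter are called *averaging*. Each has $<\kappa$ successors. Clearly $|N|=\kappa$. Let $\Lambda$ be the set of leaves.

**2.2 Definition.** Let $h$ be a run. The following nodes are *open* for $h$, with the indicated *time* $\operatorname{tm}_h$:

- those labelled $(s_\beta,n)$ or $(s_\beta,n,i)$ with $n<\omega$, at time $\omega\beta+n$;
- those labelled $(s_\beta,\omega)$ or $(s_\beta\to s_{\beta+1})$, at time $\omega(\beta+1)$.

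**2.3 Observation.** 1) Leaves are open. All successors of an open averaging node or an open guard are open. If an averaging node $\nu$ is not open, its set of open successors is not in $U_\nu$. A selector has exactly one open successor if it is open, and none otherwise.

2) The nodes reachable from an open $\nu$ through open nodes form an ultrafilter tree, with principal ultrafilters at selectors and guards. So $\operatorname{val}^h_\nu(R)$ is defined for $R\in{}^\Lambda2$. If $\nu$ is labelled $(s_\beta,0)$, this functional depends only on the letters of $h$ before round $\beta$.

3) For every $R\in{}^\Lambda2$ there is a unique run $h=h(R)$ such that $z_\beta(m)=\operatorname{val}^h_{\langle s_\beta,m\rangle}(R)$ for all its rounds $\beta$ and all $m$.

*Proof.* Part (1) follows from 1.2. For (2), time never increases along a path of open nodes, and it drops after finitely many steps. Part (3) follows from (2) by recursion. $\square_{2.3}$

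Next we compute $h(R)$ and $h(R')$, and compare them, by a monotone induction.

**2.4 Definition.** The *atoms* are $\mathrm{Val}(\nu,\varepsilon)$ for $\nu\ne o$ and $\mathrm{Mv}(s,z)$, primed copies of these, and $\mathrm{Off}(r,s)$, $\mathrm{Eq}(s,s')$, $\mathrm{Lt}(r,s')$, $\mathrm{Gt}(s,r')$, $\mathrm{Alarm}$. The *rules*, written "head $\Leftarrow$ premises", are the following, together with primed copies of (a)–(d).

(a) $\mathrm{Val}(\nu,\varepsilon)\Leftarrow\{\mathrm{Val}(\nu',\varepsilon):\nu'\in A\}$, for $\nu$ averaging and $A\in U_\nu$.

(b) $\mathrm{Val}(\nu,\varepsilon)\Leftarrow\mathrm{Val}(\nu',\varepsilon)$, for $\nu$ a selector and $\nu'\in\operatorname{suc}(\nu)$.

(c) $\mathrm{Val}(\nu,\varepsilon)\Leftarrow\mathrm{Val}(\nu',\varepsilon),\mathrm{Mv}(r,z)$, for $\nu$ a guard $(r\to s)$ with successor $\nu'$, and $\operatorname{nxt}(r,z)=s$.

(d) $\mathrm{Mv}(s,z)\Leftarrow\{\mathrm{Val}(\langle s,m\rangle,z(m)):m<\omega\}$.

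(e) $\mathrm{Off}(r,s)\Leftarrow\mathrm{Mv}(r,z)$, if $\operatorname{nxt}(r,z)$ is undefined or differs from $s$.

(f) $\mathrm{Eq}(\langle\rangle,\langle\rangle)\Leftarrow\emptyset$. Also $\mathrm{Eq}(s,s')\Leftarrow\mathrm{Eq}(r,r'),\mathrm{Mv}(r,z),\mathrm{Mv}'(r',z')$, if $s=\operatorname{nxt}(r,z)$ and $s'=\operatorname{nxt}(r',z')$.

(g) $\mathrm{Lt}(r,s')\Leftarrow\mathrm{Eq}(r,r')$ if $r'<s'$, and $\mathrm{Gt}(s,r')\Leftarrow\mathrm{Eq}(r,r')$ if $r<s$.

(h) $\mathrm{Eq}(s,s')\Leftarrow\{\mathrm{Lt}(r,s'):r\in L_s\}\cup\{\mathrm{Gt}(s,r'):r'\in L_{s'}\}$, for limit states $s,s'$.

(i) $\mathrm{Alarm}\Leftarrow\mathrm{Eq}(s,s'),\mathrm{Mv}(s,z),\mathrm{Mv}'(s',z')$, if $\operatorname{nxt}(s,z)$ and $\operatorname{nxt}(s',z')$ are both undefined.

(j) $\mathrm{Alarm}\Leftarrow\{\mathrm{Eq}(r_n,r'_n),\mathrm{Mv}(r_n,z_n),\mathrm{Mv}'(r'_n,z'_n):n<\omega\}$, if the $r_n$ are distinct and $z_n\ne z'_n$ for all $n$.

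Atoms and rules together are the *variables*. By 0.2 there are $\kappa$ of them. Given $R,R'\in{}^\Lambda2$, a variable $q$ has a truth value $q^\tau=q^\tau(R,R')$ at each ordinal time $\tau$:

- At time $0$, exactly the atoms $\mathrm{Val}(\nu,R(\nu))$ and $\mathrm{Val}'(\nu,R'(\nu))$, for $\nu\in\Lambda$, are true.
- At time $\tau+1$, a rule is the conjunction of its premises at time $\tau$. An atom is the disjunction, at time $\tau$, of itself and the rules with that head.
- At a limit time, a variable is true iff it was true earlier.

By induction, a variable which is true stays true.

**2.5 Claim.** Let $h(R)$ and $h(R')$ have entries $(s_\beta,z_\beta)$ and $(s'_\beta,z'_\beta)$.

1) Let $h$ be any run. Suppose $(s,z)$ occurs in $h$ whenever $\mathrm{Mv}(s,z)$ is true before time $\tau$. If $\mathrm{Val}(\nu,\varepsilon)$ is true at $\tau$, then $\nu$ is open for $h$, $\varepsilon=\operatorname{val}^h_\nu(R)$ and $\operatorname{tm}_h(\nu)\le\tau$. The inequality is strict unless $\nu$ is a leaf.

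2) The Mv, Off and Eq atoms which ever become true are exactly the following: $\mathrm{Mv}(s_\beta,z_\beta)$; $\mathrm{Off}(s_\beta,s)$ when $s$ is not the next state of $h(R)$; and $\mathrm{Eq}(s_\beta,s'_\beta)$. Each is true before time $\omega(\beta+1)$. The same holds for $\mathrm{Mv}'$.

3) Alarm becomes true iff the two runs have the same last round, or have different letters in infinitely many common rounds. If this is witnessed by rounds $<\beta$, then Alarm is true at time $\omega\beta+2$.

*Proof.* 1) Use induction on $\tau$. If $\nu$ is not a leaf, the premises of one of the rules (a)–(c) were true at some $\tau'$ with $\tau'+2\le\tau$. By 2.3(1), $\nu$ is open and has value $\varepsilon$. The successors used in the rule have time $\le\tau'$, so $\operatorname{tm}_h(\nu)\le\tau'+1$.

2) That no other atoms become true follows by induction on time, using (1) for $h(R)$ and its primed version for $h(R')$. Only rule (h) needs comment. Its premises imply that all rungs of $s$ and $s'$ are visited, so $s=s_\beta$ and $s'=s'_{\beta'}$ by 1.2. They also imply that each rung of $s$ is visited in a round $<\beta'$, and symmetrically. So $\beta=\beta'$.

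For the converse, we show by induction on $\beta$ that the listed atoms are true before time $\omega(\beta+1)$, and so are the correct Val atoms at all nodes labelled $(s_\beta,n)$ with $n<\omega$. At time $\omega\beta$, everything listed for earlier rounds is true. Applying a rule takes two steps. So the correct atoms at nodes labelled $(s_\beta,0)$ are true by time $\omega\beta+6$, and those at nodes labelled $(s_\beta,n)$ by time $\omega\beta+6+4n$. Rules (d)–(h) give the rest in finitely many more steps.

3) This follows from (2). $\square_{2.5}$

List the arguments of the conjunction or disjunction defining each variable in order type $\kappa$. We allow repetitions, and use the constant $1$ for an empty conjunction. For a finite Boolean combination $q$ of variables and a finite $u\subseteq\kappa$, let $q[u]$ be obtained by replacing each variable by the conjunction, respectively disjunction, of its arguments with index in $u$. By $(\odot)$,
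$$q^{\tau+1}=\lim_i\lim_u q[u]^\tau.\tag{$\odot\odot$}$$

**2.6 Definition.** 1) A *probe* $g$ has a node $\sigma_g\neq o$, a *weight* $\chi_g(a,b,b')\in\mathbb F_2$, and an expression $q_{g,\nu}$ for each $\nu\ge\sigma_g$. There are three kinds.

($\alpha$) One for each averaging $\sigma_g$ and each $A\subseteq\operatorname{suc}(\sigma_g)$ with $A\notin U_{\sigma_g}$. The weight is $1$. The expression $q_{g,\nu}$ is the constant $1$ if $\nu$ is at or above a member of $A$, and the constant $0$ otherwise.

($\beta$) One for each guard $\sigma_g$, labelled $(r\to s)$. The weight is the truth value of $b=a$, and $q_{g,\sigma_g}=\mathrm{Off}(r,s)$.

($\gamma$) One for each input $\sigma_g$. The weight is the truth value of $b\ne b'$, and $q_{g,\sigma_g}=\mathrm{Alarm}$.

In kinds ($\beta$) and ($\gamma$), a node passes its expression unchanged to its successors, except inside the copies of $D$ in 2.1(f). If the root of such a copy has the expression $q$, then the top node $(i,u)$ gets $q[u]$, and the middle node $i$ gets the formal limit $\lim_uq[u]$, evaluated in the obvious way.

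2) The *site* of $\mathrm{Val}(\nu,\varepsilon)$, of $\mathrm{Val}'(\nu,\varepsilon)$, and of the rules with these heads is $\nu$. All other variables have site $o$. Let $N_{g,\nu}$ be the downward closure of $o$ and the sites of the variables in $q_{g,\pi}$, for all non-middle $\pi$ with $\sigma_g\le\pi\le\nu$. It is a finite subtree of $N$.

3) Define $\Delta_g(R,R')\in{}^\Lambda2$ to be $q^0_{g,\nu}(R,R')$ at leaves $\nu\ge\sigma_g$, and $0$ at the other leaves.

Below, "Val atom" covers the primed ones too.

**2.7 Claim.** 1) If $\nu>\sigma_g$, each variable in $q_{g,\nu}$ either has its site in $N_{g,\nu^-}$, or is a Val atom whose site is a successor of a node of $N_{g,\nu^-}$. Hence all nodes of $N_{g,\nu}$ have depth $<|\nu|$.

2) Let $h$ be any run, and let $\nu\ge\sigma_g$ be open for $h$. Then
$$\operatorname{val}^h_\nu(\Delta_g(R,R'))=q_{g,\nu}^{\operatorname{tm}_h(\nu)}(R,R').$$

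*Proof.* 1) An argument of a variable with site $\pi$ has site $\pi$ or $o$, or is a Val atom whose site is a successor of $\pi$. Also $N_{g,\sigma_g}=\{o\}$.

2) We check that the right side obeys the recursion defining val. For kind ($\alpha$) this holds because $A\notin U_{\sigma_g}$. Consider the other kinds. At selectors and guards, neither the expression nor the time changes. In the copies of $D$, use $(\odot\odot)$. At the remaining averaging nodes, the times of the successors tend to the limit ordinal $\operatorname{tm}_h(\nu)$ along $U_\nu$. Each of the finitely many variables involved is constant on some interval $[\tau,\operatorname{tm}_h(\nu)]$ with $\tau<\operatorname{tm}_h(\nu)$. $\square_{2.7}$

## §3 The theory

We first use $\kappa$ sorts, and pass to one sort in 3.6. There is one tower $V$ on $N$, and for each leaf $\nu$ a short tower $W_\nu$ which stores bits. Let $D^+$ be $D$ with a new least node $o$ below $*$.

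**3.1 Definition.** The theory $\Sigma$ says the following.

(A) The sort $Q$ contains distinct constants $c_i$ $(i<\kappa)$.

(B) The sorts $V_\nu$ $(\nu\in N)$ form a tower, and $P$ is a linearly independent subset of $V_o$. Its elements are the *points*. Let $X_\nu(a)$ be the preimage in $V_\nu$ of the point $a$, and let $X_\nu=\bigcup_{a\in P}X_\nu(a)$.

(C) Let $Y_\nu$ be the set of $y=(g,x,x')$, where $\sigma_g\le\nu$ and $x,x'\in\prod_{\pi\in N_{g,\nu}}X_\pi$ are coherent under $p$. For each $g$ this is a definable set of finite tuples. There is a linearly independent family of *generators* $e(y)\in V_\nu$, for $y\in Y_\nu$. If $\nu=\sigma_g$, then $p(e(y))=0$. Otherwise $p(e(y))=e(y^-)$, where $y^-$ is the restriction of $y$ to $N_{g,\nu^-}$.

For the next clause let $\nu\in\Lambda$, $a\in P$ and $y=(g,x,x')\in Y_\nu$. List the entries of $x$ and $x'$ at members of $\Lambda$ as $y_1,\dots,y_k$, with $y_l\in X_{\nu_l}$. Put
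$$\varphi_{a,y}(\varepsilon_1,\dots,\varepsilon_k)=\chi_g(a,x_o,x'_o)\cdot q^0_{g,\nu}.$$
Here $q^0_{g,\nu}$ is computed with $R(\nu_l)=\varepsilon_l$ for the entries of $x$, and with $R'(\nu_l)=\varepsilon_l$ for those of $x'$. It depends on no other bits.

(D) For $\nu\in\Lambda$, the sorts $W_{\nu,\eta}$ $(\eta\in D^+)$ form a tower. There is a linear functional $\rho$ on $W_{\nu,\eta}$ for each leaf $\eta$. There is a linearly independent family $[x]\in W_{\nu,o}$, for $x\in X_\nu$. For each $\eta\in D$, the following *generators* of $W_{\nu,\eta}$ together form a linearly independent family.

- *Constants* $k^{\zeta,A}_\eta$, for non-leaves $\zeta\le\eta$ of $D$ and $A\subseteq\operatorname{suc}(\zeta)$ with $A\notin U_\zeta$. They are the entries of a thread $k^{\zeta,A}$ starting at $\zeta$. At leaves, $\rho(k^{\zeta,A}_\eta)=1$ iff $\eta$ is at or above a member of $A$.
- *Transports* $\operatorname{tr}_\eta(x,y,w_1,\dots,w_k)$, for $a\in P$, $x\in X_\nu(a)$, $y\in Y_\nu$, and $w_l\in W_{\nu_l,\eta}$ projecting to $[y_l]$. For $\eta\neq *$, the image under $p$ is $\operatorname{tr}_{\eta^-}(x,y,pw_1,\dots,pw_k)$. For $\eta=*$ it is $[x]+[x+e(y)]$. At leaves, the value of $\rho$ is $\varphi_{a,y}(\rho w_1,\dots,\rho w_k)$.
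- *Detectors* $\operatorname{dt}_\eta(v)$, for $v$ in $Q$, in $V_\pi$ with $|\pi|\le|\nu|$, or in $W_{\pi,\zeta}$ with $|\pi|<|\nu|$. They are the entries of a thread over $0$. At the leaf $(i,u)$, the value of $\rho$ is $\bigwedge_{j\in u}\psi_j(v)$.

Here the $\psi_j$ $(j<\kappa)$ are the first order formulas whose conjunction says that $v$ is *stray*, in the following sense:

- an element of $Q$ is stray if it is not a constant;
- an element of $V_o$ or $W_{\pi,o}$ is stray if it is not a finite sum of points, respectively of elements $[x]$;
- an element of any other sort is stray if it projects to $0$ at the bottom of its tower but is not a finite sum of generators.

All this is first order, in a vocabulary of size $\kappa$. It is not circular. Start with $Q$, and at stage $n$ introduce first the $V_\nu$ with $|\nu|=n$, and then the towers $W_\nu$ with $|\nu|=n$. By 2.7(1), generators are always indexed by elements introduced earlier.

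For a thread $w$ of $W_\nu$ and $\eta\in D$, write $\operatorname{val}_\eta(w)$ for $\operatorname{val}_\eta\langle\rho(w_\zeta):\zeta\text{ a leaf}\rangle$.

**3.2 Definition.** In a model of $\Sigma$, call $\varepsilon$ a *possible bit* of $x\in X_\nu$ $(\nu\in\Lambda)$ if $\operatorname{val}_*(w)=\varepsilon$ for some thread $w$ of $W_\nu$ over $[x]$. A *reading* is a family $\langle R_a:a\in P\rangle$ in ${}^\Lambda2$ for which there are threads $x^a$ of $V$ over $a$ such that each $R_a(\nu)$ is a possible bit of $x^a_\nu$.

**3.3 Observation.** 1) Every $x\in X_\nu$ has a possible bit.

2) Suppose $\varepsilon$ is a possible bit of $x\in X_\nu(a)$, $y\in Y_\nu$, and each $\varepsilon_l$ is a possible bit of $y_l$. Then $\varepsilon+\varphi_{a,y}(\varepsilon_1,\dots,\varepsilon_k)$ is a possible bit of $x+e(y)$.

3) If the model has a stray element, then for some $n$, both bits are possible for all $x\in X_\nu$ with $|\nu|>n$.

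4) Let $w$ be a thread of $W_\nu$ and $\zeta\in D$. There is a thread $k$ starting at $\zeta$, with entries in the span of the constants, such that $\rho(w_\eta+k_\eta)=\operatorname{val}_\zeta(w)$ for all leaves $\eta\ge\zeta$.

*Proof.* 1) The maps $p$ are onto.

2) Substitute threads witnessing the $\varepsilon_l$ into the transport. This gives a thread over $[x]+[x+e(y)]$ of value $\varphi_{a,y}(\varepsilon_1,\dots,\varepsilon_k)$. Add it to a thread witnessing $\varepsilon$.

3) By $(\odot)$, the detector of a stray element is a thread over $0$ of value $1$.

4) Take the locally finite sum of the $k^{\eta,A_\eta}$ over the non-leaves $\eta\ge\zeta$, where
$$A_\eta=\{\eta'\in\operatorname{suc}(\eta):\operatorname{val}_{\eta'}(w)\ne\operatorname{val}_\eta(w)\}.$$
At a leaf, $\rho$ of this sum is the parity of the number of changes of $\operatorname{val}(w)$ along the path from $\zeta$ to that leaf. $\square_{3.3}$

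**3.4 Claim.** To a model $M$ of $\Sigma$ with a reading we can assign a sequence $\mathbf d$ of $\kappa$ cardinals $\le\|M\|$, so that the following holds. Suppose $M,M'$ have the same $\mathbf d$, and some bijection between their points preserves the readings. Then every bijection $Q^M\to Q^{M'}$ preserving the constants extends to an isomorphism.

*Proof.* Apply 0.5(1) to $V$, with $F_\nu$ the span of the generators. So $F_o=0$, and we may include the threads $x^a$ in $J_o$. Let $K_\nu$ be the span of $\{j_\nu:j\in J_\sigma,\ o<\sigma\le\nu\}$. Then $X_\nu(a)=x^a_\nu+(F_\nu\oplus K_\nu)$. Put $Z_\nu=\bigcup_a(x^a_\nu+K_\nu)$.

Next apply 0.5(1) to $W_\nu$. At $\eta\in D$ use the span of the generators, and at $o$ use the span of the elements $[x]+[x+e(y)]$. The $[x]$ with $x\in Z_\nu$ are independent modulo the latter span, so we may include threads over them among the chosen threads.

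Over $[x^a_\nu]$ choose a thread of value $R_a(\nu)$. Over the other members of $Z_\nu$ choose threads of value $0$. This is possible: if there are other members, then $K_\nu\ne0$, so $V_\nu$ has a stray element, and its detector is available in $W_\nu$. By 3.3(4), we may assume that on each chosen thread, $\rho$ is constant on the leaves above the node where the thread starts.

Let $\mathbf d$ count the remaining chosen threads of all the towers, according to their starting node and, in $W_\nu$, their constant value of $\rho$.

Given $M$ and $M'$, match these remaining threads. Define the isomorphism in the order in which the sorts were introduced. At each sort, the part already defined matches the index sets of the generators. In $W_\nu$ it also matches $X_\nu$ and $Z_\nu$. Each $V_\nu$, and each $W_{\nu,\eta}$ with $\eta\in D$, has a basis consisting of its generators and the entries of the threads chosen at or below that node. The space $W_{\nu,o}$ has a basis consisting of the $[x]$ and the bottom entries of the remaining threads chosen at $o$. Map basis to basis. All symbols are preserved, since their values on these bases are prescribed in the same way in both models. $\square_{3.4}$

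**3.5 Claim.** For every family $\bar R=\langle R_a:a\in P\rangle$ in ${}^\Lambda2$ there is a model $M(\bar R)$ of $\Sigma$, with set of points $P$ and threads $x^a$ over $a$, such that:

(a) it has no stray elements and has cardinality $|P|+\kappa$;

(b) each $x\in X_\nu$ $(\nu\in\Lambda)$ has a unique possible bit $\operatorname{bit}(x)$, and $\operatorname{bit}(x^a_\nu)=R_a(\nu)$;

(c) for $x\in X_\nu(a)$ and $y\in Y_\nu$,
$$\operatorname{bit}(x+e(y))=\operatorname{bit}(x)+\varphi_{a,y}(\operatorname{bit}(y_1),\dots,\operatorname{bit}(y_k)).$$

*Proof.* Let $Q$ consist of the constants. Build the other sorts freely, in order. The space $V_\nu$ has as basis its generators and the entries of new threads $x^a$ over $a$. The space $W_{\nu,o}$ has as basis the $[x]$. For $\eta\in D$, the space $W_{\nu,\eta}$ has as basis its generators and the entries of new threads over $[x^a_\nu]$, on which $\rho$ is constantly $R_a(\nu)$. The maps $p$ are onto, and (a) holds.

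We prove (b) and (c) by induction on $|\nu|$. Since $X_\nu(a)=x^a_\nu+F_\nu$ and the $e(y)$ are independent, the formulas in (b) and (c) define a function bit on $X_\nu$. Extend it linearly to $W_{\nu,o}$. We include in the induction:

$(*)$ There are linear functionals $f_\eta$ on $W_{\nu,\eta}$ $(\eta\in D)$, each factoring through $p$, such that $f_*=\operatorname{bit}\circ p$, and $\operatorname{val}_\eta(w)=f_\eta(w_\eta)$ for every thread $w$.

[Why? On a transport put $f_\eta=\varphi_{a,y}(f_\eta w_1,\dots,f_\eta w_k)$, using $(*)$ for the $\nu_l$. Every other basis element is an entry of a designated thread, and we let $f_\eta$ be $\operatorname{val}_\eta$ of that thread.

The hypotheses of 0.5(2),(3) hold. For transports, use the induction hypothesis and the fact that ultralimits commute with $\varphi_{a,y}$. For the other basis elements, we need only that $\operatorname{val}_\zeta(k^{\zeta,A})=0$. Finally, $f_*=\operatorname{bit}\circ p$ on the basis. For transports this is the formula in (c). For detectors it holds because nothing is stray, and for the rest it is clear.]

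By $(*)$, $\operatorname{bit}(x)$ is the only possible bit of $x$. $\square_{3.5}$

**3.6 Definition.** Number the sorts by $i<\kappa$, with $Q$ numbered $0$. The one-sorted theory $T_0$ has an additional unary function $\iota$. It says that the $c_i$ are distinct, $\iota(c_i)=c_0$ and $\iota(\iota(x))=c_0$. It also says that $\Sigma$ holds when sort number $i$ is interpreted as $\iota^{-1}(c_i)$. Functions are replaced by their graphs, and relations are false outside their sorts.

So a model of $T_0$ is a model of $\Sigma$ together with a pure set $\iota^{-1}(c)$, possibly empty, for each stray $c\in Q$.

## §4 Few models above $\kappa^+$

This section does not use $\square_\kappa$.

**4.1 Main Claim.** Every model $M$ of $T_0$ of cardinality $\ge\kappa^{++}$ has a reading with at most $\kappa$ distinct members.

*Proof.* For a reading $\langle R_a:a\in P\rangle$, write $h_a=h(R_a)$. First we show

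$(*)_1$ There are a reading and an ordinal $\beta_*<\kappa^+$ such that:

(a) there are at most $\kappa$ restrictions $h_a\restriction(\beta_*+1)$;

(b) if some $h_a$ has a round $>\beta_*$, then there are points $b\ne b'$ such that Alarm is true for $(R_b,R_{b'})$ at time $\omega(\beta_*+1)$.

[Why? *Case 1: there is a stray element.* By 3.3(3), choose a reading which vanishes on all leaves of depth $>n$. Leaves above a node labelled $(\langle\rangle,k)$ have depth $\ge k$. So every node labelled $(\langle\rangle,\omega)$ has value $0$. Therefore each run which reaches round $1$ reads the zero letter there and stops. There are at most $2^{\aleph_0}$ such runs. Let $\beta_*=1$.

*Case 2: there is none.* By induction on the sorts, $\|M\|\le|P|+\kappa$, so $|P|\ge\kappa^{++}$. Take any reading. Let $\beta_*$ be the least $\beta$ for which there are $b\ne b'$ whose runs either have the same last round $<\beta$, or differ in infinitely many letters before round $\beta$. By the pigeonhole principle, $\beta_*<\kappa^+$. Clause (b) holds by 2.5(3).

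Below each $\beta<\beta_*$, any two runs differ in finitely many letters. So they differ in countably many letters below $\beta_*+1$. Thus there are at most $\kappa^{\aleph_0}=\kappa$ restrictions of each length, and there are at most $\kappa$ lengths.]

Fix this reading, and threads $x^a$ witnessing it. By (a), it suffices to prove

$(*)_2$ If $h_a\restriction(\beta_*+1)=h_{a'}\restriction(\beta_*+1)$, then there is a thread $x$ over $a$ such that $R_{a'}(\nu)$ is a possible bit of $x_\nu$ for all $\nu\in\Lambda$.

For a probe $g$ and points $b,b'$, the generators $e(g,x^b\restriction N_{g,\nu},x^{b'}\restriction N_{g,\nu})$ form a thread starting at $\sigma_g$. Call $\chi_g(a,b,b')\Delta_g(R_b,R_{b'})$ its *effect*. Suppose we add to $x^a$ a family of such threads, finitely many starting at each node. Only finitely many are nonzero at any given node, so the sum is a thread over $a$. By 3.3(2), $R_a$ plus the sum of the effects gives possible bits for it.

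So we must cancel $w=R_a+R_{a'}$ by effects. From now on, openness and values refer to $h_a$. We treat the nodes $\sigma$ in order of depth, adding effects to $w$. After $\sigma$ is treated, the current $w$ will have value $0$ at every open successor of $\sigma$. Treating $\sigma$ changes $w$ only above $\sigma$.

*The node $o$.* At the inputs of rounds $\beta\le\beta_*$, the value is already $0$, by 2.3(2),(3). Suppose an open input of a round $\beta>\beta_*$ has value $1$. Use its probe of kind ($\gamma$), with $b,b'$ from $(*)_1$(b). By 2.7(2), the effect has value $\mathrm{Alarm}^{\omega\beta}=1$ at that input.

*An averaging node $\sigma$.* Let $A$ be the set of its open successors of value $1$. Then $A\notin U_\sigma$. If $\sigma$ is open, this is because $\sigma$ has value $0$; otherwise it follows from 2.3(1). Use the probe of kind ($\alpha$) for $\sigma$ and $A$, with $b=b'=a$.

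*A guard $(r\to s)$ which is not open, but whose successor is open and has value $1$.* Then $r=s_\beta$ for some round $\beta$, and $s$ is not the next state. Use the probe of kind ($\beta$), with $b=b'=a$. By 2.7(2) and 2.5(2), its effect has value $\mathrm{Off}(r,s)^{\omega(\beta+1)}=1$ at the successor.

In all other cases, the open successors already have value $0$, by 2.3(1).

Every leaf is open. So $w$ vanishes at a leaf once its predecessor has been treated, and is not changed there afterwards. At most two of the threads used start at any one node. This proves $(*)_2$. $\square_{4.1}$

**4.2 Conclusion.** If $\kappa^{++}\le\mu<\aleph_{\kappa^+}$, then $I(\mu,T_0)\le2^\kappa$.

*Proof.* There are at most $\kappa$ cardinals $\le\mu$. By 3.4 and 4.1, a model of cardinality $\mu$ is determined by:

- the sequence $\mathbf d$;
- at most $\kappa$ members of ${}^\Lambda2$, each with the number of points carrying it;
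- for each cardinal $\lambda\le\mu$, the number of stray $c\in Q$ with $|\iota^{-1}(c)|=\lambda$.

Each item has at most $2^\kappa$ possible values. $\square_{4.2}$

## §5 Many models in $\kappa^+$

We show that when no alarm is raised, the run of a point does not depend on the thread used to read it.

**5.1 Hypothesis.** $\square_\kappa$ holds, and the runs $h_\alpha$ are as in 1.3. For $\alpha<\kappa^+$, let $R_\alpha$ be constant on the leaves at or above each input $\langle s,m\rangle$. Its value there is $z(m)$ if $(s,z)$ occurs in $h_\alpha$, and $0$ if $s$ is not visited. So $h(R_\alpha)=h_\alpha$.

For $E\subseteq\kappa^+$, let $M_E=M(\langle R_\alpha:\alpha\in E\rangle)$. For a thread $x$ of $V$ over a point of $M_E$, put $R^x(\nu)=\operatorname{bit}(x_\nu)$.

**5.2 Main Claim.** In $M_E$, every thread $x$ over a point $a$ satisfies $h(R^x)=h_a$.

*Proof.* Consider the computation of 2.4 for $(R^x,R^{x'})$, where $x,x'$ are threads over points $b,b'$. Say that $\nu$ is *read* at time $\tau$ if $\mathrm{Val}(\nu,0)$ or $\mathrm{Val}(\nu,1)$ is then true. We prove by induction on $\tau$:

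$\boxtimes_\tau$ (a) The truth value at time $\tau$ of a variable with site $\nu$ depends only on $x_\nu,x'_\nu$. For a Val atom, it depends only on $x_{\nu^-},x'_{\nu^-}$.

(b) Whether $\nu$ is read at time $\tau$ depends only on $b$. The same holds for the primed atoms and $b'$.

In particular, variables with site $o$ depend only on $b,b'$. The main step is

$\circledast$ Suppose $\nu$ is open for $h_a$ and is not a leaf, and $\boxtimes_\tau$ holds for all $\tau\le\operatorname{tm}_{h_a}(\nu)$. Then, for threads $x$ over $a$, $\operatorname{val}^{h_a}_\nu(R^x)$ depends only on $x_{\nu^-}$.

[Why? Let $\pi$ range over the ultrafilter tree of 2.3(2) above $\nu$, and let $F_\pi$ be the span of the generators of $V_\pi$. Given $y\in Y_\pi$ with probe $g$, extend its two coherent sequences to threads $x^1,x^2$, over points $b,b'$. Put
$$f_\pi(e(y))=\chi_g(a,b,b')\cdot q_{g,\pi}^{\operatorname{tm}_{h_a}(\pi)}(R^{x^1},R^{x^2}).$$
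If $\pi>\sigma_g$, this depends only on $y^-$, by 2.7(1) and $\boxtimes$.

If $\pi=\sigma_g$, we claim that it is $0$. For kind ($\alpha$) this is the definition. For the other kinds the variable has site $o$, so we may compute with the original threads $x^b,x^{b'}$. In kind ($\beta$), a nonzero weight means $b=a$. The guard $\pi$ is open for $h_a$, so Off is false by 2.5(2). In kind ($\gamma$), a nonzero weight means $b\ne b'$. Then Alarm is false, by 1.3 and 2.5(3).

So $f_\pi$ is well defined, and by 0.5(2) its linear extension to $F_\pi$ factors through $p$. This includes the case $\pi=\nu$. By 2.7(2), the hypothesis of 0.5(3) holds, with preimages taken from the same $x^1,x^2$.

Now let $x,\tilde x$ be threads over $a$. Nothing is stray, so $v=x+\tilde x$ has its entries in the spaces $F_\pi$. By 3.5(c), $R^x(\pi)+R^{\tilde x}(\pi)=f_\pi(v_\pi)$ at leaves. Hence
$$\operatorname{val}^{h_a}_\nu(R^x)+\operatorname{val}^{h_a}_\nu(R^{\tilde x})=f_\nu(v_\nu),$$
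which is $0$ if $v_{\nu^-}=0$.]

*Case 1: $\tau=0$.* We need that $\operatorname{bit}(x_\nu)$ depends only on $x_{\nu^-}$, for $\nu\in\Lambda$. We use induction on $|\nu|$. For $y\in Y_\nu$ with probe $g$, consider
$$f(e(y))=\varphi_{a,y}(\operatorname{bit}(y_1),\dots,\operatorname{bit}(y_k)).$$
If $\nu>\sigma_g$, it depends only on $y^-$, by 2.7(1) and the induction hypothesis. If $\nu=\sigma_g$, the probe has kind ($\gamma$), and the value is $0$ because Alarm is false at time $0$. By 0.5(2), $f$ vanishes on the kernel of $p$ in $F_\nu$. Now apply 3.5(c).

*Case 2: $\tau$ is a limit.* This is immediate.

*Case 3: from $\tau$ to $\tau+1$.* Each argument of a variable with site $\nu$ has site $\nu$ or $o$, or is a Val atom at a successor of $\nu$. This gives the first sentence of (a). Val atoms at leaves never change, so let $\nu$ be a non-leaf. By symmetry we treat only the unprimed atoms.

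The node $\nu$ is read at $\tau+1$ iff the following holds at some $\tau'<\tau$:

- for averaging $\nu$, the set of read successors is in $U_\nu$;
- for a selector, some successor is read;
- for a guard, its successor is read and one of the Mv atoms of 2.4(c) is true.

By the induction hypothesis this depends only on $b$, which proves (b).

Suppose $\nu$ is read at $\tau+1$. The Mv atoms true at times $\le\tau$ are the same for $x$ as for $x^b$, so their pairs occur in $h_b$. Apply 2.5(1) with $h=h_b$. The node $\nu$ is open for $h_b$ and has time $\le\tau$, and the only true atom $\mathrm{Val}(\nu,\varepsilon)$ has $\varepsilon=\operatorname{val}^{h_b}_\nu(R^x)$. By $\circledast$, this depends only on $x_{\nu^-}$. The induction is complete.

So the same Mv atoms eventually become true for all threads over $a$. By 2.5(2), these atoms determine the run. $\square_{5.2}$

**5.3 Conclusion.** If $\square_\kappa$ holds, then $I(\kappa^+,T_0)=2^{\kappa^+}$.

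*Proof.* An isomorphism preserves points, threads and possible bits. By 5.2 it preserves the run of each point. The set of last rounds of these runs in $M_E$ is $E$. So the models $M_E$, for $E\subseteq\kappa^+$ of cardinality $\kappa^+$, are pairwise non-isomorphic. Each has cardinality $\kappa^+$. $\square_{5.3}$

## §6 The counterexample

**6.1 Theorem.** Assume that $\kappa$ is a singular strong limit cardinal of uncountable cofinality, $\square_\kappa$ holds, and $2^\kappa<2^{\kappa^+}$. Then there is a complete, one-sorted first order theory $T$ of cardinality $\kappa$ such that
$$I(\kappa^+,T)>2^\kappa\ge I(\mu,T)\quad\text{whenever }\kappa^{++}\le\mu<\aleph_{\kappa^+}.$$
If $2^\kappa=\kappa^+$, we may require $I(\kappa^+,T)=2^{\kappa^+}$.

*Proof.* The theory $T_0$ has at most $2^\kappa$ completions, and each satisfies the upper bound by 4.2. By 5.3, one of them has more than $2^\kappa$ models of cardinality $\kappa^+$. If $2^\kappa=\kappa^+$, then $\operatorname{cf}(2^{\kappa^+})>2^\kappa$ by König's theorem, so one of them has $2^{\kappa^+}$ such models. $\square_{6.1}$

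**6.2 Conclusion.** If $0^\sharp$ does not exist, in particular if $V=L$, then Conjecture 0.1 fails for a theory of cardinality $\beth_{\omega_1}$. So if ZFC is consistent, it does not prove 0.1.

*Proof.* Let $\kappa=\beth_{\omega_1}$. If $0^\sharp$ does not exist, Jensen's covering theorem [DeJe75] gives $2^\kappa=\kappa^+=(\kappa^+)^L$. The principle $\square_\kappa$ holds in $L$ [Je72], so it holds in $V$ with the same sequence. Apply 6.1. $\square_{6.2}$

**6.3 Remark.** The theory $T$ is superstable, because an unsuperstable theory has $2^\mu$ models in each $\mu>|T|$ [Sh:c, VIII].

**6.4 Question.** Is 0.1 consistent relative to large cardinals? Can it fail for a theory of cardinality $\aleph_1$?
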